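\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Loss}{\mathcal{L}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Robust Multiclass Linear Classification with Constant-Factor Error\\
in Fully Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
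\maketitle

\begin{abstract}
A multiclass linear classifier gives a point of $\R^n$ the label with the largest of $k$ linear scores. We study how to learn one from Gaussian examples when an adversary has corrupted a $\tau$-fraction of them. For general $k$, the best error known in time $\poly(n,k,1/\epsilon)$ is $\tilde O(k^{3/2}\sqrt{\tau})+\epsilon$. Error $O(\tau)+\epsilon$ was known only for $k\le3$, or in time exponential in $k/\epsilon$. We obtain error $C\tau+\epsilon$ for every $k$ in time $\poly(n,k,1/\epsilon)$, where $C$ is an absolute constant. This is optimal up to the value of $C$. The algorithm is not told $\tau$, the adversary may alter points as well as labels, and the classes may be arbitrary convex sets. Part of the proof parallels the analysis of binary iterative hard thresholding under adversarial noise by Matsumoto and Mazumdar, which bounds the mean of every subset of a Gaussian sample. We bound the mean and the covariance together. This lets us cut any non-negligible part of the sample into polynomially many cells, such that on cells carrying half of its mass the signed sum of the examples withstands a constant fraction of corruptions.
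\end{abstract}

\section{Introduction}

A multiclass linear classifier is a function $f:\R^n\to[k]$ of the form
\[
f(x)=\argmax_{a\in[k]}\ \bigl(\langle w_a,x\rangle+c_a\bigr),
\]
with ties broken in a fixed order. From clean examples it can be learned by linear programming. With adversarial labels and an arbitrary distribution of $x$, no constant-factor approximation of the best error is possible in polynomial time under complexity assumptions, even for $k=2$ \cite{Dan16,Tie23}. The standard benchmark is therefore the Gaussian distribution.

Write $\opt$ for the error of the best classifier in the class. For two classes and Gaussian $x$, error $O(\opt)+\epsilon$ is attainable in time $\poly(n,1/\epsilon)$ \cite{ABL17,DKS18a}. Error $\opt+\epsilon$ is not, under lattice assumptions \cite{DKR23,Tie23}. So a constant factor is the right target.

For more classes, Diakonikolas, Iakovidis, Kane and Zarifis \cite{DIKZ25} reached error $O(\opt)+\epsilon$ with $n\,2^{\poly(k/\epsilon)}$ samples. Diakonikolas, Iakovidis and Ma \cite{DIM26} then asked which error guarantees are attainable in time $\poly(n,k,1/\epsilon)$. They gave three:
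\begin{itemize}
\item $\tilde O(k^{3/2}\sqrt{\opt})+\epsilon$ for general $k$;
\item $O(\opt)+\epsilon$ for $k=3$;
\item $C_f\,\tilde O(k)\,\opt+\epsilon$ when the best classifier $f$ satisfies a geometric regularity condition, on which $C_f$ depends.
\end{itemize}
The general bound says nothing once $\opt$ exceeds $k^{-3}$, and it is not linear in $\opt$ even for $k=4$.

Their work isolates two obstacles. First, the examples that help to separate two given classes are far from Gaussian, because the other classes cut them off. Second, if each pair of classes is learned separately, one corrupted example can damage $k-1$ pairs.

We overcome both, and part of our analysis has a counterpart in 1-bit compressed sensing. Binary iterative hard thresholding (BIHT) updates its estimate by a signed sum of the measurement vectors on which the estimate errs. Matsumoto and Mazumdar \cite{MM23} showed that it tolerates adversarial sign flips by splitting this sum in two. The clean part points towards the signal, by the \emph{restricted approximate invertibility condition} of \cite{MM22}. The corrupted part is a sum of at most $\tau m$ of the $m$ Gaussian vectors. They bound \emph{every} such sum at once, so the adversary's choice does not matter. The price is an error term of order $\tau\sqrt{\log(1/\tau)}$.

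\subsection{Our Contributions}

We answer the question of \cite{DIM26} up to an absolute constant. For every $k$, our algorithm runs in time $\poly(n,k,1/\epsilon)$ and has error
\[
O(\opt)+\epsilon ,
\]
where the hidden constant does not depend on $k$, $n$, $\opt$ or the geometry of the classifier. Theorem~\ref{thm:main} is more general than this in three ways.
\begin{enumerate}
\item The adversary may inspect the sample and replace whole examples. This is the nasty noise, or strong contamination, model \cite{BEK02}.
\item The target may be any labeling whose $k$ classes are convex. Examples are Voronoi diagrams, and oblique decision trees whose leaves have distinct labels.
\item The distribution of $x$ may be any unknown distribution whose density is at most $B$ times the Gaussian density. The running time is polynomial in $B$, and the constant in the error does not depend on $B$.
\end{enumerate}
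As in the general algorithm of \cite{DIM26}, the output is not itself a multiclass linear classifier. Our sample size is polynomial in $n$, whereas theirs is linear in $n$. Our constant is large, and we have not tried to reduce it.

The main technical result is a decomposition theorem. The subset bound behind \cite{MM23} says that a part of a Gaussian sample of mass $s$ has squared mean $O(\log(1/s))$. The same budget of $\log(1/s)$ also pays for distorting the covariance. We show that a part with heavy tails can be split so as to use up this budget twice as fast as the split adds to it. Splitting must therefore stop while the cells still have inverse-polynomial mass. On the final cells, the comparison of clean and corrupted parts from \cite{MM23} goes through with absolute constants and no logarithm.

\subsection{Other Related Works}

The invertibility approach has been extended to other quantized measurement models \cite{CY24}. Those models have a single unknown vector.

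Several of our ingredients have precedents. The pairwise form of our hypothesis follows \cite{DIM26}. Weights on pairs of an example and a wrong label go back to \cite{FS97}, boosting with the logistic loss to \cite{FHT00}, and bounded weights as a defence against malicious noise to \cite{Ser03}.

The spectral test for fourth moments, and the deletion of points that violate a Gaussian tail bound, come from robust statistics \cite{DKKLMS16,DKS18a}. Splitting a sample along a polynomial of large variance is the multifilter technique \cite{DKS18b}. The closest version to ours is \cite{DKLPP23}, which splits along quadratics of whitened data to list-decode a covariance matrix.

A determinant serves as the potential for outlier removal in \cite{DV04}, and entropy is traded against covariance in the measure decompositions of \cite{Eld20}. Partitions into well-conditioned pieces are used for learning in \cite{DKT21}, where the conditioning depends on the dimension, and in \cite{DKKLZ24}, for regions cut out by a few known polynomials. We need absolute constants on an arbitrary part of the sample.

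\paragraph{Organization.}
Section~\ref{sec:prelim} describes the model and the algorithm. Section~\ref{sec:main} states the learning theorem and the decomposition theorem, which are proved in Sections~\ref{sec:pf-main} and~\ref{sec:pf-tech}. The supporting lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. For $B\ge1$, a distribution $\D$ is \emph{$B$-smooth} if $\D(E)\le B\gamma(E)$ for all measurable $E$. A \emph{quadric} is a set $\{Q>0\}$ or $\{Q\ge0\}$, where $Q$ is a polynomial of degree at most two. We write $\I$ for an indicator, $\|\cdot\|_F$ for the Frobenius norm, and $H$ for entropy in nats. For a number $r\in(0,1)$, $H(r)$ is the entropy of $(r,1-r)$. Running time is counted in exact real arithmetic, including elementary functions and matrix factorizations.

\begin{definition}[Pairwise separable labeling]
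A measurable $f:\R^n\to[k]$ is \emph{pairwise separable} if for all $a<b$ there is an affine function $p_{ab}\not\equiv0$ with $p_{ab}\ge0$ on $f^{-1}(a)$ and $p_{ab}\le0$ on $f^{-1}(b)$.
\end{definition}

Every labeling with convex classes is pairwise separable, by the separating hyperplane theorem. (If a class is empty, take $p_{ab}$ constant.) This includes all multiclass linear classifiers.

\begin{definition}[Corrupted sample]
Let $x_1^*,\dots,x_m^*$ be independent draws from $\D$. A sequence $(x_i,y_i)_{i\in[m]}$ in $\R^n\times[k]$ is a \emph{$\tau$-corrupted sample} if $(x_i,y_i)=(x_i^*,f(x_i^*))$ for all but at most $\tau m$ indices. The exceptional indices are \emph{corrupted}, and the others are \emph{clean}.
\end{definition}

A \emph{weight} is a vector $u\in[0,1]^m$. Its \emph{mass} is $|u|=\frac1m\sum_iu_i$. For $C\subseteq\R^n$, the weight $u_C$ has entries $u_i\,\I(x_i\in C)$. When $u\ne0$, the symbols $\E_u$ and $\Pr_u$ refer to an index $i$ drawn with probability proportional to $u_i$, and we omit the subscript $i$ inside them.

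Put $z=(1,x)\in\R^{n+1}$ and $M_u=\E_u[zz^{\mathsf T}]$. When $M_u$ is nonsingular, $\tilde z=M_u^{-1/2}z$ is the \emph{whitened} point, so that $\E_u[\tilde z\tilde z^{\mathsf T}]=I$. For signs $\sigma\in\{-1,1\}^m$, define
\begin{equation}\label{eq:h}
h_u(\sigma)=\E_u[\sigma\,\tilde z].
\end{equation}
When $u$ is the indicator of the misclassified examples, this is the direction of the BIHT update, written in whitened coordinates.

\subsection{Pairwise Scores and the Learning Algorithm}

The algorithm keeps a set $S\subseteq[m]$ of active examples, and a score $F_{ab}=-F_{ba}:\R^n\to\R$ for each pair of distinct labels. The scores define a classifier. We set $\hat f(x)=a$ if $F_{ab}(x)>0$ for every $b\ne a$. At most one label has this property, and if none does we set $\hat f(x)=1$.

For $i\in S$ and $b\ne y_i$, let
\[
\omega_{ib}=\frac{\exp(-F_{y_ib}(x_i))}{1+\sum_{c\ne y_i}\exp(-F_{y_ic}(x_i))}.
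\]
For $a<b$, define a weight $v^{ab}$ and signs $\sigma^{ab}$ by
\[
(v^{ab}_i,\sigma^{ab}_i)=
\begin{cases}
(\omega_{ib},+1)&\text{if } i\in S,\ y_i=a,\\
(\omega_{ia},-1)&\text{if } i\in S,\ y_i=b,\\
(0,+1)&\text{otherwise.}
\end{cases}
\]
For $i\in S$ we have $\sum_{a<b}v^{ab}_i=Z_i/(1+Z_i)$, where $Z_i=\sum_{c\ne y_i}\exp(-F_{y_ic}(x_i))$. If $\hat f(x_i)\ne y_i$, then some $F_{y_ic}(x_i)\le0$, so $Z_i\ge1$. Hence
\begin{equation}\label{eq:budget}
\tfrac12\,\I\bigl(i\in S,\ \hat f(x_i)\ne y_i\bigr)\ \le\ \sum_{a<b}v^{ab}_i\ \le\ 1
\qquad\text{for all } i\in[m].
\end{equation}

The parameters $\xi,R,\mu,\beta,\kappa$ used next are fixed in Section~\ref{sec:constants}.

\begin{definition}[Crowded quadric]
A quadric $E$ is \emph{crowded} if
\[
\tfrac1m\,\#\{i\in S:x_i\in E\}>2\bigl(B\gamma(E)+\xi\bigr).
\]
\end{definition}

The subroutine \textsc{Decompose} (Algorithm~\ref{alg:dec}) takes a weight $v$. It returns either a crowded quadric or a partition of $\R^n$ into cells. A cell $C$ is \emph{large} if $|v_C|\ge\beta$.

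\begin{algo}[The learner]\label{alg:learn}
The input is the sample, $B$ and $\epsilon$.
\begin{enumerate}
\item Set $S=\{i:\|x_i\|_2\le R\}$, and set all scores to zero.
\item For each $a<b$ with $|v^{ab}|\ge\mu$, run \textsc{Decompose}$(v^{ab})$.
\item If some call returned a crowded quadric $E$, remove from $S$ every $i$ with $x_i\in E$, for one such $E$. Go to step 2.
\item Otherwise, look for a pair $a<b$ and a large cell $C$ of its partition such that $u=v^{ab}_C$ has $\|h_u(\sigma^{ab})\|_2\ge1/68$. If there is one, take the function $\psi$ of Lemma~\ref{lem:weak}, add $4\kappa\psi$ to $F_{ab}$, subtract it from $F_{ba}$, and go to step 2.
\item Return $\hat f$.
\end{enumerate}
\end{algo}

\subsection{Constants and Parameters}\label{sec:constants}

Fix $\alpha=1/8000$. Given $k\ge2$, $B\ge1$ and $\epsilon\in(0,1)$, set
\begin{gather*}
\mu=\frac{\epsilon}{2k^2},\qquad
R^2=\frac{8Bn}{\epsilon},\qquad
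\beta=\frac{\mu^3}{e^6B^2},\qquad
G=2e^7(1+R^2)\frac{B^2}{\beta^2},\qquad
\beta_0=\frac{\beta}{G^2},\\
U=\frac{R^2}{2}+n\ln\frac{20B}{\beta_0},\qquad
\xi=\frac{\beta_0}{4U},\qquad
\kappa=\frac{\beta}{5000},\qquad
T=\Bigl\lceil\frac{\ln k}{2\kappa^2}\Bigr\rceil .
\end{gather*}
These numbers and their reciprocals are at most $\poly(n,k,B,1/\epsilon)$. None of them depends on $m$ or $\tau$. Note that $\xi\le\beta_0/4\le\epsilon/8$.

\section{Main Result and Technical Overview}\label{sec:main}

The guarantee is uniform: one event, which depends only on the clean points, covers every corruption level and every adversary.

\begin{theorem}\label{thm:main}
Let $k\ge2$, $B\ge1$ and $\epsilon,\rho\in(0,1)$. There is $m_0=\poly(n,k,B,1/\epsilon,\ln(e/\rho))$ with the following property. Let $\D$ be $B$-smooth, let $f:\R^n\to[k]$ be pairwise separable, and let $m\ge m_0$. With probability at least $1-\rho$ over $x_1^*,\dots,x_m^*$, for every $\tau\ge0$ and every $\tau$-corrupted sample, Algorithm~\ref{alg:learn} returns a classifier $\hat f$ with
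\[
\Pr_{x\sim\D}\bigl[\hat f(x)\ne f(x)\bigr]\le 32002\,\tau+\epsilon .
\]
The running time, and the time to evaluate $\hat f$, are $\poly(m,n,k,B,1/\epsilon)$.
\end{theorem}

The setting of \cite{DIM26} is the case $B=1$ with corruptions confined to the labels.

\begin{corollary}\label{cor:agnostic}
Let $(x,y)$ be a random element of $\R^n\times[k]$ with $x\sim\gamma$. Let $\opt$ be the infimum of $\Pr[f(x)\ne y]$ over multiclass linear classifiers $f$. With $\poly(n,k,1/\epsilon,\ln(e/\rho))$ samples and time, one can find $\hat f$ such that, with probability at least $1-\rho$,
\[
\Pr[\hat f(x)\ne y]\le32003\,\opt+\epsilon .
\]
\end{corollary}

\subsection{A Weak Invertibility Condition under Adversarial Noise}

The invertibility condition of \cite{MM22,MM23} asks the update to be close to the ideal step. We ask only for a constant correlation with the true normal vector. However, we need it under weights that are far from Gaussian.

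\begin{definition}[Weak invertibility]
A nonzero weight $u$ is \emph{weakly invertible} if $M_u$ is nonsingular and, for every unit vector $\theta\in\R^{n+1}$ and all $\sigma\in\{-1,1\}^m$,
\[
\Pr\nolimits_u\bigl[\sigma\langle\theta,\tilde z\rangle<0\bigr]\le\alpha
\quad\Longrightarrow\quad
\langle\theta,h_u(\sigma)\rangle\ge\frac1{68}.
\]
\end{definition}

A general part of a Gaussian sample need not have this property. For example, most of it may lie in a thin slab around the separating hyperplane. A few flipped labels outside the slab can then cancel all the correct ones inside. The main technical theorem repairs this by a partition. It is deterministic.

\begin{theorem}[Decomposition into weakly invertible cells]\label{thm:dec}
Suppose that $\|x_i\|_2\le R$ for all $i\in S$. Let $v$ be a weight supported on $S$ with $|v|\ge\mu$. In time $\poly(m,n,1/\beta_0)$, \textsc{Decompose}$(v)$ returns either a crowded quadric, or a partition of $\R^n$ such that:
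\begin{enumerate}
\item[(i)] there are at most $1/\beta_0$ cells, and each is an intersection of at most $1/\beta_0$ quadrics;
\item[(ii)] $v_C$ is weakly invertible for every large cell $C$;
\item[(iii)] $\sum_{C\text{ large}}|v_C|\ge|v|/2$.
\end{enumerate}
\end{theorem}

\subsection{Technical Overview}

The proof of Theorem~\ref{thm:main} has three steps.

\paragraph{Step I: the sample.}
No quadric holds many more clean points than its Gaussian measure allows. So most active points in a crowded quadric are corrupted, and all deletions together cost at most $\tau m$ clean examples. This and the final generalization bound are the only uses of randomness.

\paragraph{Step II: the decomposition.}
Let $\Phi(u)$ be the relative entropy, with respect to $\gamma$, of the Gaussian that has the mean and covariance of $u$. If no quadric is crowded, then
\[
\Phi(u)\le\ln(B/|u|)+3
\]
for every weight $u$ of non-negligible mass. If some whitened quadratic has large variance under $u$, we split along one of its level sets. We choose the level so that the average of $\Phi$ rises by twice the entropy of the split. The average of the upper bound rises by only that entropy. So the final partition of $v$ has entropy at most $\ln(B/|v|)+3$, which puts half of the mass in large cells. Large cells have bounded fourth moments, and this implies weak invertibility.

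\paragraph{Step III: the error.}
A large cell in which at most an $\alpha$-fraction of the weight is corrupted gives an update that lowers a logistic loss. The decrease is only inverse-polynomial, but this affects the running time and not the error. When the algorithm stops, more than an $\alpha$-fraction of \emph{every} large cell is corrupted. By \eqref{eq:budget}, an example has total weight at most one over all pairs of labels. Up to $\epsilon$, the total weight is therefore $O(\tau/\alpha)$, and so is the error. No factor of $k$ appears.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:pf-main}

\subsection{Intermediate Results}

Call $\psi:\R^n\to\{-1,0,1\}$ an \emph{elementary rule} if
\[
\psi(x)=\I(x\in C)\,\bigl(\I(q(x)>t)-\I(q(x)<-t)\bigr),
\]
where $q$ is affine, $t\ge0$, and $C$ is an intersection of at most $1/\beta_0$ quadrics. Let $\mathcal H$ be the set of classifiers that arise from zero scores after at most $T$ updates. Here an update adds $4\kappa\psi$ to some $F_{ab}$ and subtracts it from $F_{ba}$, for an elementary rule $\psi$.

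The next three lemmas are proved in Appendix~\ref{app:learn}.

\begin{lemma}\label{lem:vc}
There is $m_0=\poly(n,k,B,1/\epsilon,\ln(e/\rho))$ such that for $m\ge m_0$, with probability at least $1-\rho$,
\[
\Bigl|\tfrac1m\#\{i:x_i^*\in E\}-\D(E)\Bigr|\le\xi
\]
for every quadric $E$ and every set $E=\{x:\hat f(x)\ne f(x)\}$ with $\hat f\in\mathcal H$.
\end{lemma}

\begin{lemma}\label{lem:weak}
Let $C$ be an intersection of at most $1/\beta_0$ quadrics. Suppose that $u=v_C$ has $|u|\ge\beta$, that $M_u$ is nonsingular, and that $\|h_u(\sigma)\|_2\ge1/68$. Then one can find in polynomial time an elementary rule $\psi$ with
\[
\frac1m\sum_iv_i\sigma_i\psi(x_i)\ge\kappa .
\]
\end{lemma}

\begin{lemma}\label{lem:stop}
Algorithm~\ref{alg:learn} makes at most $m$ deletions in step 3 and at most $T$ updates in step 4.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
By Lemma~\ref{lem:stop} and Theorem~\ref{thm:dec}, the algorithm runs in polynomial time and returns some $\hat f\in\mathcal H$. Assume the event of Lemma~\ref{lem:vc}. Let $J$ be the set of corrupted indices, so that $|J|\le\tau m$.

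\emph{Few clean examples are discarded.} By Markov's inequality, $\D(\|x\|_2>R)\le Bn/R^2=\epsilon/8$. So step 1 discards at most $(\epsilon/8+\xi)m$ clean examples. A quadric $E$ contains at most $(B\gamma(E)+\xi)m$ clean examples. Hence each deletion in step 3 removes more corrupted examples than clean ones. In total, step 3 removes at most $\tau m$ clean examples.

\emph{Few active examples are misclassified.} Consider the last execution of step 2. Every call in it returned a partition. Fix $a<b$ with $|v^{ab}|\ge\mu$, fix a large cell $C$ of its partition, and put $u=v^{ab}_C$. Step 4 made no update, so $\|h_u(\sigma^{ab})\|_2<1/68$.

Since $M_u$ is nonsingular and $p_{ab}\not\equiv0$, there is a unit vector $\theta$ such that $p_{ab}(x)$ is a positive multiple of $\langle\theta,\tilde z\rangle$. We have $\langle\theta,h_u(\sigma^{ab})\rangle<1/68$. Weak invertibility therefore gives
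\[
\Pr\nolimits_u\bigl[\sigma^{ab}\,p_{ab}(x)<0\bigr]>\alpha .
\]
A clean index with $u_i>0$ has $f(x_i)=y_i\in\{a,b\}$, and so $\sigma_i^{ab}p_{ab}(x_i)\ge0$. It follows that $\frac1m\sum_{i\in J}u_i\ge\alpha|u|$. Summing over the large cells and using Theorem~\ref{thm:dec}(iii), we get
\[
\frac1m\sum_{i\in J}v_i^{ab}\ge\frac\alpha2\,|v^{ab}|
\qquad\text{whenever } |v^{ab}|\ge\mu .
\]
Now sum over all pairs. The upper bound in \eqref{eq:budget} gives
\[
\sum_{a<b}|v^{ab}|
\le\frac2\alpha\cdot\frac1m\sum_{i\in J}\sum_{a<b}v_i^{ab}+\frac{k^2\mu}{2}
\le\frac{2\tau}{\alpha}+\frac\epsilon4 .
\]
The lower bound in \eqref{eq:budget} then gives
\[
\tfrac1m\#\{i\in S:\hat f(x_i)\ne y_i\}\le\frac{4\tau}{\alpha}+\frac\epsilon2=32000\,\tau+\frac\epsilon2 .
\]

\emph{Conclusion.} An index with $\hat f(x_i^*)\ne f(x_i^*)$ is corrupted, or clean and discarded, or active and misclassified. Adding the three bounds and applying Lemma~\ref{lem:vc} once more,
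\[
\Pr_{x\sim\D}[\hat f(x)\ne f(x)]
\le\tau+\Bigl(\frac\epsilon8+\xi+\tau\Bigr)+\Bigl(32000\,\tau+\frac\epsilon2\Bigr)+\xi
\le32002\,\tau+\epsilon .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:agnostic}]
Put $\epsilon'=\epsilon/10^5$, and fix a multiclass linear classifier $f$ with error at most $\opt+\epsilon'$. By Hoeffding's inequality, a sample of size at least $\ln(2/\rho)/\epsilon'^2$ is $(\opt+2\epsilon')$-corrupted with respect to $f$, with probability at least $1-\rho/2$. Apply Theorem~\ref{thm:main} with $B=1$, accuracy $\epsilon'$ and failure probability $\rho/2$. Then
\[
\Pr[\hat f(x)\ne y]\le(\opt+\epsilon')+32002(\opt+2\epsilon')+\epsilon'\le32003\,\opt+\epsilon.\qedhere
\]
\end{proof}

\section{Proof of the Main Technical Theorem (Theorem~\ref{thm:dec})}\label{sec:pf-tech}

\subsection{Discussion and Preliminaries}

In this section and in Appendices~\ref{app:subset} and~\ref{app:split}, every weight is supported on $S$, and $\|x_i\|_2\le R$ for $i\in S$. We first give a sufficient condition for weak invertibility that can be tested.

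\begin{definition}[Regular weight]
A nonzero weight $u$ is \emph{regular} if $M_u$ is nonsingular and, for every symmetric matrix $A$,
\[
\E_u\bigl[(\tilde z^{\mathsf T}A\tilde z-\tr A)^2\bigr]\le1090\,\|A\|_F^2 .
\]
\end{definition}

This says that an explicit quadratic form in $A$ is positive semidefinite. So in polynomial time we can either confirm it or find a violating $A$.

\begin{claim}\label{claim:reg}
Every regular weight is weakly invertible.
\end{claim}

\begin{proof}
Let $\theta$ be a unit vector and let $p=\langle\theta,\tilde z\rangle$. Then $\E_up^2=1$. Taking $A=\theta\theta^{\mathsf T}$ gives $\E_up^4\le1091\le34^2$. As in \cite{MM23}, split the update into a clean part and a corrupted part:
\[
\langle\theta,h_u(\sigma)\rangle=\E_u[\sigma p]=\E_u|p|-2\,\E_u\bigl[|p|\,\I(\sigma p<0)\bigr].
\]
By H\"older's inequality, $1=\E_up^2\le(\E_u|p|)^{2/3}(\E_up^4)^{1/3}$, so $\E_u|p|\ge1/34$. If $\Pr_u[\sigma p<0]\le\alpha$, then H\"older's inequality also gives
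\[
\E_u\bigl[|p|\,\I(\sigma p<0)\bigr]\le(\E_up^4)^{1/4}\alpha^{3/4}\le\sqrt{34}\cdot8000^{-3/4}\le\frac1{136}.
\]
Hence $\langle\theta,h_u(\sigma)\rangle\ge1/34-2/136=1/68$.
\end{proof}

\subsection{The Potential}

For a positive semidefinite matrix $M$ with eigenvalues $\lambda_1,\dots,\lambda_{n+1}$, let
\[
\Delta(M)=\frac12\sum_j(\lambda_j-1-\ln\lambda_j)=\frac12\bigl(\tr M-(n+1)-\ln\det M\bigr).
\]
Each term of the sum is nonnegative, and $\Delta(M)=\infty$ exactly when $M$ is singular. Define $\Phi(u)=\Delta(M_u)$. Call $u$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\Phi(u)\le\ln\frac{B}{|u|}+3 .
\end{equation}

The next two lemmas are proved in Appendices~\ref{app:subset} and~\ref{app:split}.

\begin{lemma}[Uniform subset bound]\label{lem:subset}
If $|u|\ge\beta_0$ and $u$ is not admissible, then one can find a crowded quadric in time $\poly(m,n)$.
\end{lemma}

\begin{remark}
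Suppose that only labels are corrupted. On the event of Lemma~\ref{lem:vc} no quadric is crowded, so \eqref{eq:adm} holds for all weights of mass at least $\beta_0$ at once. Identity \eqref{eq:phi} below shows that $\Phi(u)\ge\frac12\|\E_ux\|_2^2$. For $B=1$, any $sm$ active points with $s\ge\beta_0$ thus have a sum of norm at most $sm\sqrt{2\ln(1/s)+6}$. This is the type of estimate that controls the adversary in \cite{MM23}. We use the covariance part of \eqref{eq:adm} as well.
\end{remark}

\begin{lemma}[Splitting]\label{lem:split}
Let $u$ be admissible but not regular, with $|u|\ge\beta$. Then one can find in time $\poly(m,n)$ a quadric $E$ such that $r=\Pr_u[x\in E]$ lies in $[G^{-2},1-G^{-2}]$ and
\begin{equation}\label{eq:gain}
r\,\Phi(u_E)+(1-r)\,\Phi(u_{E^c})\ge\Phi(u)+2H(r).
\end{equation}
\end{lemma}

\begin{algo}[\textsc{Decompose}$(v)$]\label{alg:dec}
Grow a binary tree of subsets of $\R^n$, with root $\R^n$. Process each node $C$ as follows, with $u=v_C$.
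\begin{enumerate}
\item If $u$ is not admissible, stop and return the crowded quadric of Lemma~\ref{lem:subset}.
\item Otherwise, if $|u|\ge\beta$ and $u$ is not regular, take $E$ from Lemma~\ref{lem:split} and give $C$ the children $C\cap E$ and $C\cap E^c$.
\item Otherwise $C$ is a leaf.
\end{enumerate}
When all nodes have been processed, return the leaves.
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
The root has mass at least $\mu\ge\beta_0$. Only nodes of mass at least $\beta$ are split, and each child receives at least a $G^{-2}$-fraction of that mass. So every node has mass at least $\beta_0$, and Lemma~\ref{lem:subset} applies whenever it is called. At every stage the tree has at most $1/\beta_0$ leaves, and hence depth at most $1/\beta_0$. This gives the running time and (i).

Suppose that a partition is returned. A large leaf was not split, so its weight is regular. Claim~\ref{claim:reg} gives (ii).

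It remains to prove (iii). For a node $C$, put $\pi_C=|v_C|/|v|$. Let $H(\pi)=\sum_{C\text{ leaf}}\pi_C\ln(1/\pi_C)$ and $\Lambda=\ln(B/|v|)+3$. All nodes are admissible, including the leaves that are not large. In particular, all values of $\Phi$ in the tree are finite.

Multiply \eqref{eq:gain} at each internal node $C$ by $\pi_C$, and sum. The values of $\Phi$ telescope, and the entropies add up to $H(\pi)$ by the chain rule. Since $\Phi(v)\ge0$, we get
\[
\sum_{C\text{ leaf}}\pi_C\,\Phi(v_C)\ge2H(\pi).
\]
On the other hand, \eqref{eq:adm} at the leaves gives
\[
\sum_{C\text{ leaf}}\pi_C\,\Phi(v_C)\le\sum_{C\text{ leaf}}\pi_C\Bigl(\ln\frac{B}{\pi_C|v|}+3\Bigr)=H(\pi)+\Lambda .
\]
Therefore $H(\pi)\le\Lambda$.

A leaf that is not large has $|v_C|<\beta\le|v|^3/(e^6B^2)$. This means that $\ln(1/\pi_C)>2\Lambda$. By Markov's inequality, the numbers $\pi_C$ of such leaves sum to at most $1/2$. This proves (iii).
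\end{proof}

\appendix

\section{Proof of the Uniform Subset Bound (Lemma~\ref{lem:subset})}\label{app:subset}

\begin{proof}
Let $\bar x$ and $\Sigma$ be the mean and covariance of $x$ under $u$. Then $\det M_u=\det\Sigma$ and $\tr M_u=1+\tr\Sigma+\|\bar x\|_2^2$. Hence
\begin{equation}\label{eq:phi}
\Phi(u)=\tfrac12\|\bar x\|_2^2+\tfrac12\bigl(\tr\Sigma-n-\ln\det\Sigma\bigr).
\end{equation}
Write $\nu(E)=\frac1m\#\{i\in S:x_i\in E\}$. Since $u_i\le1$, we have $\nu(E)\ge|u|\Pr_u[x\in E]$. Put $s=|u|/(20B)$.

\emph{Case 1: $\Sigma$ has an eigenvalue below $s^2$.} Let $w$ be a unit eigenvector for it, and let
\[
E=\{x:\langle w,x-\bar x\rangle^2\le4s^2\}.
\]
By Chebyshev's inequality, $\nu(E)\ge\frac34|u|$. The set $E$ is a slab of width $4s$, so $\gamma(E)\le4s/\sqrt{2\pi}\le2s$. Also $\xi\le\beta_0/4\le|u|/4$. Therefore
\[
2\bigl(B\gamma(E)+\xi\bigr)\le2\Bigl(\frac{|u|}{10}+\frac{|u|}{4}\Bigr)<\frac34|u|,
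\]
and $E$ is crowded.

\emph{Case 2: $\Sigma\succeq s^2I$.} Let $\ell$ be the logarithm of the density of $\mathcal N(\bar x,\Sigma)$ with respect to $\gamma$:
\[
\ell(x)=\tfrac12\|x\|_2^2-\tfrac12(x-\bar x)^{\mathsf T}\Sigma^{-1}(x-\bar x)-\tfrac12\ln\det\Sigma .
\]
This polynomial has degree at most two, and it has three properties.
\begin{itemize}
\item $\E_u\ell=\Phi(u)$, by \eqref{eq:phi}.
\item $\ell(x_i)\le R^2/2+n\ln(1/s)\le U$ for all $i\in S$.
\item $\gamma(\ell\ge t)\le e^{-t}$ for all $t$, by Markov's inequality and $\int e^{\ell}\,d\gamma=1$.
\end{itemize}
Suppose that $\nu(\ell\ge t)\le2(Be^{-t}+\xi)$ for every $t$. With $t_0=\ln(2B/|u|)>0$, we would get
\[
\Phi(u)\le t_0+\int_{t_0}^{\infty}\Pr\nolimits_u[\ell\ge t]\,dt
\le t_0+\frac{2Be^{-t_0}}{|u|}+\frac{2\xi U}{|u|}
\le\ln\frac{B}{|u|}+\ln2+1+\frac12 .
\]
Here the integrand vanishes for $t>U$. The bound would make $u$ admissible, contrary to the hypothesis.

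So some $t$ has $\nu(\ell\ge t)>2(Be^{-t}+\xi)$, and then $\{\ell\ge t\}$ is crowded. Raising $t$ to the smallest value $\ell(x_i)\ge t$ with $i\in S$ preserves this inequality. It therefore suffices to try the values $\ell(x_i)$, $i\in S$.
\end{proof}

\section{Proof of the Splitting Lemma (Lemma~\ref{lem:split})}\label{app:split}

\begin{proof}
Since $u$ is admissible, $M_u$ is nonsingular. Since $u$ is not regular, we can find a symmetric $A$ with $\|A\|_F=1$ such that
\[
g(x)=\tilde z^{\mathsf T}A\tilde z-\tr A
\]
has $\E_ug^2>1090$. Note that $\E_ug=0$. Throughout this proof, $\tilde z$ is whitened with respect to $u$.

\emph{Step (a): $g$ is bounded.} Each eigenvalue $\lambda$ of $M_u$ satisfies $\frac12(\lambda-1-\ln\lambda)\le\Phi(u)$. So
\[
\ln(1/\lambda)\le2\Phi(u)+1\le2\ln(B/\beta)+7 .
\]
For $i\in S$ this gives $\|\tilde z_i\|_2^2\le e^7(B/\beta)^2(1+R^2)=G/2$. Also $|\tr A|\le\sqrt{n+1}\le G/2$. Thus $|g(x_i)|\le G$.

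\emph{Step (b): $g$ has a heavy tail.} After replacing $A$ by $-A$ if necessary, there is $t>0$ with
\begin{equation}\label{eq:tail}
r:=\Pr\nolimits_u[g\ge t]\ge e^{1-t/10}+G^{-2}.
\end{equation}
Indeed, if this failed for both signs and all $t>0$, then
\[
\E_ug^2=\int_0^G2t\,\Pr\nolimits_u\bigl[|g|\ge t\bigr]\,dt
\le\int_0^\infty4t\,e^{1-t/10}\,dt+\int_0^G\frac{4t}{G^2}\,dt
=400e+2<1090 .
\]
As in Appendix~\ref{app:subset}, such a $t$ can be found among the values $|g(x_i)|$. Let $E=\{g\ge t\}$. From \eqref{eq:tail} we have $r\ge G^{-2}$ and
\begin{equation}\label{eq:t}
t\ge10\ln(e/r)\ge10 .
\end{equation}
Moreover, $0=\E_ug\ge rt-(1-r)G$. Hence $1-r\ge t/(G+t)\ge10/(G+10)\ge G^{-2}$.

\emph{Step (c): the gain in potential.} If $M_{u_E}$ or $M_{u_{E^c}}$ is singular, then \eqref{eq:gain} holds trivially. Otherwise put
\[
N_1=M_u^{-1/2}M_{u_E}M_u^{-1/2},\qquad N_2=M_u^{-1/2}M_{u_{E^c}}M_u^{-1/2}.
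\]
We have $rM_{u_E}+(1-r)M_{u_{E^c}}=M_u$ and $rN_1+(1-r)N_2=I$. So the trace terms cancel in both of the following equalities:
\begin{align}
r\,\Phi(u_E)+(1-r)\,\Phi(u_{E^c})-\Phi(u)
&=-\frac r2\ln\det N_1-\frac{1-r}{2}\ln\det N_2\notag\\
&=r\,\Delta(N_1)+(1-r)\,\Delta(N_2)\ \ge\ r\,\Delta(N_1).\label{eq:pyth}
\end{align}
Let $D=\|N_1-I\|_F$. By the Cauchy--Schwarz inequality,
\[
D\ge\tr\bigl(A(N_1-I)\bigr)=\E_{u_E}\,g\ge t\ge10 .
\]
For every $\delta>-1$,
\[
\delta-\ln(1+\delta)=\int_0^\delta\frac{y}{1+y}\,dy\ge\frac{\delta^2}{2(1+|\delta|)} .
\]
Apply this to the eigenvalues of $N_1-I$. Each has absolute value at most $D$, and their squares sum to $D^2$. Together with \eqref{eq:t}, this gives
\[
\Delta(N_1)\ge\frac{D^2}{4(1+D)}\ge\frac D5\ge\frac t5\ge2\ln\frac er .
\]
Finally, $H(r)\le r\ln(e/r)$, because $-(1-r)\ln(1-r)\le r$. So the right side of \eqref{eq:pyth} is at least $2H(r)$, which proves \eqref{eq:gain}.
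\end{proof}

\section{Proofs of the Intermediate Results (Lemmas~\ref{lem:vc}--\ref{lem:stop})}\label{app:learn}

\subsection{Proof of Lemma~\ref{lem:vc}}

\begin{fact}[\cite{VC71}]\label{fact:vc}
Suppose that a family of sets induces at most $\Pi$ different subsets on any $2m$ points, and that $m\ge2/\xi^2$. Draw $m$ points independently from $\D$. With probability at least $1-4\Pi e^{-m\xi^2/8}$, the empirical frequency of every set in the family is within $\xi$ of its probability.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:vc}]
The polynomials of degree at most two form a vector space of dimension at most $N=(n+1)^2$. So the sets $\{Q>0\}$ have VC dimension at most $N$. The sets $\{Q\ge0\}$ are their complements. By Sauer's lemma, quadrics induce at most $\Pi_0=2(2m+1)^N$ subsets on any $2m$ points.

Let $L=\lceil1/\beta_0\rceil+2$. The values of an elementary rule on these points are determined by the subsets induced by $L$ quadrics. The values of a classifier in $\mathcal H$ are determined by those of $T$ elementary rules, together with $T$ pairs of labels. (Pad with the zero rule if there are fewer than $T$ updates.) The target $f$ is fixed. So the family in the lemma has
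\[
\Pi\le\Pi_0+k^{2T}\Pi_0^{LT},\qquad\text{and hence}\qquad\ln\Pi=O\bigl(NLT\ln(km)\bigr).
\]
The numbers $N$, $L$, $T$ and $1/\xi$ are polynomially bounded and do not depend on $m$. So for a suitable polynomial $m_0$, every $m\ge m_0$ satisfies $m\ge2/\xi^2$ and $4\Pi e^{-m\xi^2/8}\le\rho$. Now apply Fact~\ref{fact:vc}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weak}}

\begin{proof}
Write $h=h_u(\sigma)$, and let $q(x)=\langle h,\tilde z\rangle/\|h\|_2$. This is an affine function with $\E_uq^2=1$ and $\E_u[\sigma q]=\|h\|_2\ge1/68$. For $t\ge0$, let $\psi_t=\I(q>t)-\I(q<-t)$.

The integral $\int_0^{34}\psi_t\,dt$ equals $q$ clipped to $[-34,34]$. It differs from $q$ by $\max\{|q|-34,0\}$, which is at most $q^2/136$. Hence
\[
\int_0^{34}\E_u[\sigma\psi_t]\,dt\ge\frac1{68}-\frac1{136}=\frac1{136}.
\]
So some $t$ has $\E_u[\sigma\psi_t]\ge1/4624$. We can find it by trying $t=0$ and the values $|q(x_i)|$. Put $\psi=\I(x\in C)\,\psi_t$. Then
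\[
\frac1m\sum_iv_i\sigma_i\psi(x_i)=|u|\,\E_u[\sigma\psi_t]\ge\frac{\beta}{4624}\ge\kappa .\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stop}}

\begin{proof}
A crowded quadric contains at least one active point, so there are at most $m$ deletions. To count the updates, consider the loss
\[
\Loss=\frac1m\sum_{i\in S}\ln\Bigl(1+\sum_{c\ne y_i}\exp\bigl(-F_{y_ic}(x_i)\bigr)\Bigr).
\]
It is nonnegative, it starts at no more than $\ln k$, and a deletion cannot increase it.

Consider an update of the pair $a<b$ by the rule $\psi$. Let $\Loss(\delta)$ be the loss after adding $\delta\psi$ to $F_{ab}$ and subtracting it from $F_{ba}$. Only the terms with $y_i\in\{a,b\}$ depend on $\delta$. Each has the form
\[
\ln\bigl(c_1+c_2\,e^{-\delta\sigma_i^{ab}\psi(x_i)}\bigr),
\qquad c_1,c_2>0,\qquad\frac{c_2}{c_1+c_2}=v_i^{ab}.
\]
Its derivative at $\delta=0$ is $-v_i^{ab}\sigma_i^{ab}\psi(x_i)$. Its second derivative is at most $\psi(x_i)^2/4\le1/4$ for every $\delta$. So $\Loss''\le1/4$, and Lemma~\ref{lem:weak} gives $\Loss'(0)\le-\kappa$. Therefore
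\[
\Loss(4\kappa)\le\Loss(0)-4\kappa^2+\frac{(4\kappa)^2}{8}=\Loss(0)-2\kappa^2 .
\]
Hence there are at most $\ln k/(2\kappa^2)\le T$ updates.
\end{proof}

\end{document}
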